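\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\spc}{\operatorname{sc}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kzC}{\textsc{$(k,z)$-Clustering}}
\newcommand{\kMedian}{\textsc{$k$-Median}}
\newcommand{\kMeans}{\textsc{$k$-Means}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
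\allowdisplaybreaks

\title{Tight Space Bounds for Euclidean Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many bits are needed to store the cost function of Euclidean \kzC, for all center sets at once, within a factor $1\pm\eps$. Zhu, Tian, Huang and Huang showed that a quantized coreset is optimal when $k$ is constant and the dimension is large, and asked what happens for large $k$. We determine the space complexity of \kMedian\ and \kMeans\ up to logarithmic factors, for every $k\ge2$ and every dimension $d$: for $n$ points it is
\[
\tilde\Theta\big(d\cdot\min\{n,\;k\,\eps^{-2d/(d+3)}\}\big).
\]
In high dimension and for large $n$ this is $\tilde\Theta(kd/\eps^2)$, polynomially less than the cost of writing down an optimal coreset. For $z>2$ we obtain the tight bound $\tilde\Theta(d\min\{n,k^{2-2/z}\eps^{-2},k\eps^{-z}\})$ whenever $d\ge\log(1/\eps)$. As an application, we determine the coreset size for \kMedian\ and \kMeans\ in every fixed dimension, up to factors polylogarithmic in the input parameters.
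\end{abstract}

\tableofcontents

\section{Introduction}

In Euclidean \kzC\ we are given a dataset $P\subseteq\R^d$ and look for a set $C$ of $k$ centers that minimizes $\cost_z(P,C):=\sum_{p\in P}\dist^z(p,C)$. The cases $z=1$ and $z=2$ are \kMedian\ and \kMeans. A large dataset is often replaced by a summary from which the cost of every center set can be recovered within a factor $1\pm\eps$. The standard summary is an \emph{$\eps$-coreset}, a weighted subset of $P$ with this property. After a long line of work \cite{CSS21,CLSS22,HLW24,HHLX26}, the optimal coreset size in unrestricted dimension is known to be $\tilde\Theta(\Psi)$, where
\[
\Psi:=\min\big\{k^{\frac{2z+2}{z+2}}\eps^{-2},\;k\eps^{-z-2}\big\}.
\]

Zhu, Tian, Huang and Huang \cite{ZTHH24} asked for the number of \emph{bits} when the summary may be arbitrary. By quantizing a coreset they obtained the upper bound $\tO(d\Psi)$, and their main theorem is a lower bound whose leading term is
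\begin{equation}\label{eq:old}
\Omega\Big(kd\min\Big\{\frac1{\eps^2},\frac d{\log d},\frac nk\Big\}\Big).
\end{equation}
The two bounds nearly match when $k$ is constant and $d,n\ge\eps^{-2}$. They are polynomially far apart when $k$ is large, and also when $d$ is small. Two questions were left open in \cite{ZTHH24}: what is the true space complexity, and does a coreset remain an optimal compression scheme for large $k$?

We answer both questions for \kMedian\ and \kMeans. The bound $d\Psi$ is not optimal for large $k$, even though $\Psi$ is the optimal coreset size. The lower bound \eqref{eq:old} is not optimal either, unless the dimension is large.

\subsection{Problem Definition and Our Results}

We use the model of \cite{ZTHH24}. A dataset is a multiset of at most $n$ points of the grid $[\Delta]^d$, and a center set is a nonempty set of at most $k$ points of $\R^d$.

\begin{definition}[Space complexity]
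The number $\spc(n,\Delta,k,z,d,\eps)$ is the least $S$ for which there are an encoder and a decoder with the following property. The encoder maps each dataset $P$ to a string of $S$ bits, called its \emph{sketch}. Given the sketch and any center set $C$, the decoder returns a value in $(1\pm\eps)\cost_z(P,C)$. Both may depend on the six parameters, and their running time is not restricted.
\end{definition}

Throughout, $z\ge1$ is a constant and $0<\eps\le1/2$. Hidden constants depend only on $z$, and a tilde hides factors polynomial in $L:=\log(2nkd\Delta/\eps)$. Put
\[
\Gamma:=\begin{cases}\eps^{-2}&\text{if }1\le z\le2,\\ \min\{k^{1-2/z}\eps^{-2},\ \eps^{-z}\}&\text{if }z>2.\end{cases}
\]
Table~\ref{tab:results} compares our bounds with the earlier ones.

\begin{table}[h]
\centering
\caption{Space complexity for $k\ge2$ and large $n,\Delta$, up to logarithmic factors. The earlier upper bounds come from quantized coresets \cite{ZTHH24,CSS21,HHLX26}; for $d=1$, the coreset of \cite{HM04} gives $k/\eps$.}\label{tab:results}
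\smallskip
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Range & Earlier lower bound & Earlier upper bound & Tight bound (new)\\\hline
$z\le2$, $d\ge\log(1/\eps)$ & $kd\min\{\eps^{-2},d\}$ & $d\min\{\Psi,kd\eps^{-2}\}$ & $kd\,\eps^{-2}$\\\hline
$z\le2$, every $d$ & $kd\min\{\eps^{-2},d\}$ & $d\min\{\Psi,kd\eps^{-2}\}$ & $kd\,\eps^{-2d/(d+3)}$\\\hline
$z>2$, $d\ge\log(1/\eps)$ & $kd\min\{\eps^{-2},d\}$ & $d\min\{\Psi,kd\,\Gamma\}$ & $kd\,\Gamma$\\\hline
\end{tabular}
\end{table}

\head{Space upper bounds.} Our first result holds for all values of the parameters.

\begin{theorem}[Space upper bounds]\label{thm:upper}
$\spc(n,\Delta,k,z,d,\eps)\le\tO\big(d\cdot\min\{n,\ k\,\Gamma^{d/(d+3)}\}\big)$.
\end{theorem}

The proof is in Section~\ref{sec:upper}. For $z\le2$ the bound is at most $\tO(kd/\eps^2)$, which improves on $d\Psi$ by the factor $\min\{k^{z/(z+2)},\eps^{-z}\}$. For \kMeans\ with $k\ge\eps^{-4}$, for example, $kd/\eps^4$ becomes $kd/\eps^2$. Since $\Psi$ is the optimal coreset size \cite{HHLX26}, storing a coreset with $d$ or more bits per point is not an optimal scheme for large $k$.

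\head{Space lower bounds.} Our lower bounds need the same grid size as \eqref{eq:old}.

\begin{theorem}[Space lower bounds]\label{thm:lower}
Let $n\ge k\ge2$, $\Delta\ge k^{1/d}\sqrt d/\eps$ and $\Lambda:=\lceil\log_2(2/\eps)\rceil$.
\begin{enumerate}
\item For every $z\ge1$, $\spc(n,\Delta,k,z,d,\eps)\ge\Omega\big(d\cdot\min\{n,\ k\,\eps^{-2d/(d+3)}\}/\Lambda^{11}\big)$.
\item For $z>2$, $\spc(n,\Delta,k,z,d,\eps)\ge\Omega\big(d\cdot\min\{n,\ k\,\Gamma\,\eps^{z(20z+6)/d}\}/\Lambda^{5z+1}\big)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:lower}. Together, the two theorems give the following.

\begin{corollary}[Tight space complexity]\label{cor:tight}
Under the assumptions of Theorem~\ref{thm:lower},
\[
\spc(n,\Delta,k,z,d,\eps)=\tilde\Theta\big(d\cdot\min\{n,\ k\,\Gamma^{d/(d+3)}\}\big)
\]
whenever $1\le z\le2$, or $d=\Omega(\log(1/\eps))$, or $k=O(1)$.
\end{corollary}

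The corollary leaves out one case: $z>2$ with $k$ unbounded and $d=o(\log(1/\eps))$. There our bounds differ by a factor $\eps^{-O(1/d)}$, and we do not determine the exact exponent. We also do not optimize logarithmic factors. In particular, for $z\le2$ and $d/\log d\ge\eps^{-2}$, the bound \eqref{eq:old} is better than Theorem~\ref{thm:lower} by such a factor, and Theorem~\ref{thm:upper} shows that it is nearly tight.

\head{Application: coresets in fixed dimension.} In low dimension our sketch is a coreset. We deduce that, for fixed $d$, the optimal coreset size for \kMedian\ and \kMeans\ is $\tilde\Theta(k\eps^{-2d/(d+3)})$; see Corollary~\ref{cor:coreset}. So coresets are an optimal compression scheme in fixed dimension, for every $k\ge2$.

\subsection{Technical Overview}

We describe the ideas for $z\le2$. Think of $P$ as $k$ equally large pieces, each in a unit ball. After discretization there are $\exp(\tO(kd))$ center sets, so $\tO(kd/\eps^2)$ random points estimate all costs. Stored in full, they take $\tO(kd^2/\eps^2)$ bits.

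\head{Lemma~\ref{lem:multi}: Many coarse samples and few precise ones.} From $2^j$ Gaussian projections of a point, its distance to any given center set can be estimated with error about $2^{-j/2}$. We write the cost as a telescoping sum over these precisions, as in the multilevel Monte Carlo method \cite{Hei01,Gil08}. The $j$-th difference has variance about $2^{-j}$, so it needs only $2^{-j}kd/\eps^2$ samples, each of about $2^j$ bits. Every level therefore costs $\tO(kd/\eps^2)$ bits. This sketch may touch more points than a coreset, but it spends very few bits on most of them.

\head{Lemma~\ref{lem:lowdim}: One partition for all convex functions.} In low dimension we cut each piece into about $s^{-d}$ cells of diameter $s$, and replace each cell by $d+1$ random points with the same mass and barycenter. The error then comes only from the nonlinear part of the distance function, which is a difference of convex functions. We show that the cells can be chosen so that \emph{every} convex $1$-Lipschitz function has average Jensen gap $\tO(s^2)$. The variance per cell drops from $s^2$ to $s^3$, and the total error becomes $s^{(d+3)/2}$.

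\head{Lemmas~\ref{lem:block} and~\ref{lem:family}: Reading a dataset through its Fourier transform.} Two centers create a kink along their bisector. By moving them apart and interpolating, we isolate the sums $\sum_p|\ip pu-b|$ from the cost, for any $z$. These sums give access to the Fourier transform of the dataset. In high dimension, each point consists of a short address and a payload of $\Omega(d)$ bits. Derivatives of the Fourier transform reveal the Hadamard transform of the payloads, and Parseval's identity finishes the proof. This replaces the principal angles of \cite{ZTHH24}, which allow fewer than $d$ points per block.

\subsection{Other Related Work}

\noindent\textbf{Coresets and their encodings.} Recent streaming and distributed algorithms \cite{WWXZ26,CWWZ26} encode coresets compactly, and still spend at least $d$ bits per point. For \kMeans, projecting onto $O(k/\eps^2)$ dimensions \cite{FSS20} before taking a coreset suggests a sketch of $\tO(k(d+\Psi)/\eps^2)$ bits, which reaches our bound only when $d\ge\Psi$. Hu, Huang, Li and Xu \cite{HHLX26} proved that, for $z\ge2$, coresets in metrics of large doubling dimension $D$ have optimal size $\tilde\Theta(kD\Gamma)$. This is the same expression as our bound for bits in $\R^d$. Our second lower bound uses the idea of distant active copies from \cite{HLW24,HHLX26}. Subtracting two queries to cancel the inactive copies, and unbiased summaries drawn from the vertices of a polytope, also appear in \cite{HHLX26}.

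\head{Low dimension.} For fixed $d$, coresets of size $O(k\eps^{-d}\log n)$ \cite{HM04} and $\tO(k\eps^{-2})$ \cite{CSS21} were known for \kMedian\ and \kMeans. The exponent $2d/(d+3)$ is familiar from problems with a single hyperplane query: approximation of zonoids \cite{Mat96}, the metric entropy of shallow ReLU networks \cite{SX24}, and sketches for support vector machines \cite{LLW23}. For constant $d$, Lemma~\ref{lem:block} is a variant of the lower bounds known in that setting; here we need it uniformly in $d$. Subspace sketches in higher dimension are studied in \cite{LWW21}.

\head{Tools.} Our decomposition uses radii in the manner of Mettu and Plaxton \cite{MP03}. The partition lemma combines the approximation of convex functions by Dudley and Bronshtein \cite{Dud74,Bro76} with a minimax and rounding argument of the kind used for spanning trees with low crossing number \cite{CW89,Har09}. The passage from hinge functions to Fourier coefficients goes back to Barron and Breiman \cite{Bar93,Bre93}.

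\section{Preliminaries}\label{sec:prelim}

We write $\ball$ for the closed unit ball and $f_C(p):=\dist^z(p,C)$, and we identify a multiset with its counting measure. We use the following standard facts; see \cite{Ver18} for (F1)--(F3).

\begin{itemize}
\item[(F1)] Let $\|\cdot\|_{\psi_2}$ be the sub-Gaussian norm. Centering increases it by at most a constant factor, and $\|\max_{i\le k}|X_i|\|_{\psi_2}=O(\sqrt{\log 2k})\max_i\|X_i\|_{\psi_2}$. For independent centered variables, $\|\sum_iX_i\|_{\psi_2}^2=O(\sum_i\|X_i\|_{\psi_2}^2)$. For $u\ge1$, we have $|X|=O(\sqrt u)\|X\|_{\psi_2}$ with probability $1-2e^{-u}$.
\item[(F2)] (Bernstein.) A sum of independent centered variables, each bounded by $R$ and with total variance $v$, is $O(\sqrt{vu}+Ru)$ in absolute value with probability $1-2e^{-u}$. In particular, a sum of independent indicators with mean $\mu$ is $O(\mu+u)$ with this probability.
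\item[(F3)] A ball of radius $R$ in $\R^d$ is covered by $(1+2R/r)^d$ balls of radius $r$. The unit ball contains at least $\sigma^{-d}$ points at pairwise distance at least $\sigma$.
\item[(F4)] (Gilbert--Varshamov.) There are at least $e^{N/8}$ words in $\{0,1\}^N$ at pairwise Hamming distance at least $N/4$.
\item[(F5)] (Markov.) A real polynomial $\pi$ of degree at most $\Lambda$ satisfies $\max_{[0,a]}|\pi'|\le(2\Lambda^2/a)\max_{[0,a]}|\pi|$.
\end{itemize}

For the upper bounds it is enough to consider finitely many center sets.

\begin{lemma}[A net of center sets]\label{lem:net}
There is a family $\calN$ of center sets, depending only on the parameters, with $\log|\calN|=O(kdL)$ and the following properties. Let $P$ have more than $k$ distinct points, and let $\eps\le\eta\le1/2$. Then $|P|$ and $(1\pm\eta)$-estimates of the costs on $\calN$ determine $(1\pm O(\eta))$-estimates of all costs. Moreover, a weighted subset of $P$ of total weight $|P|$ that is $(1\pm\eta)$-accurate on $\calN$ is an $O(\eta)$-coreset.
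\end{lemma}

\begin{proof}
All data points have norm at most $R:=\Delta\sqrt d$. Let $\calN$ consist of the center sets contained in $\frac{\eps}{n\sqrt d}\Z^d\cap\frac{3R}\eps\ball$. If $\dist(0,C)>R/\eps$, then $f_C(p)\in(1\pm O(\eps))f_C(0)$ for every grid point $p$, and only the total weight matters. Otherwise, centers of norm above $2R/\eps$ serve no grid point. Discard them and round the others to the lattice. Every distance changes by at most $\eps/n$. By Minkowski's inequality, the $z$-th root of the cost of any weighted set of total weight at most $n$ changes by at most $\eps$. Finally, two distinct points of $P$ share a center, so $\cost_z(P,C)^{1/z}\ge1/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}: Space Upper Bounds}\label{sec:upper}

\subsection{Proof of Theorem~\ref{thm:upper}}

Storing $P$ takes $\tO(nd)$ bits, and only $\tO(kd)$ bits if $P$ has at most $k$ distinct points. So assume that it has more, and let $\OPT\ge2^{-z}$ be its optimal cost. We first decompose $P$ into regular parts.

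\begin{lemma}[Decomposition into layers]\label{lem:layers}
The dataset $P$ can be partitioned into $O(k)$ single points and $O(\log n)$ \emph{layers}. Each layer consists of $O(k)$ \emph{pieces} with the same number $m$ of points. After rescaling by a power of two that depends on the layer,
\begin{enumerate}
\item every piece has diameter at most $1$;
\item every ball of radius $1/4$ contains at most $2^zm$ points of the layer;
\item $km\le2^{z+1}\OPT$, with $\OPT$ measured in the rescaled units.
\end{enumerate}
\end{lemma}

Fix a layer and work in its units. Choose an \emph{anchor} $a_U\in U$ in each piece $U$. For a center set $C$, define
\[
F(C):=\frac1m\sum_U\sum_{p\in U}f_C(p),\qquad \tau_U:=1+\dist(a_U,C),\qquad W:=1+\frac1k\sum_U\tau_U^z.
\]
On $a_U+\ball$ we have $\dist(\cdot,C)\le\tau_U$, so $f_C$ is $z\tau_U^{z-1}$-Lipschitz there. Since $\tau_U\le2+\dist(p,C)$ for $p\in U$, the third property gives
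\begin{equation}\label{eq:W}
kmW=O(\cost_z(P,C)).
\end{equation}
We will also use that
\begin{equation}\label{eq:tau}
\tau_U^{z-2}\le\eps^2\,\Gamma\,W\qquad\text{whenever }\tau_U\le1/\eps.
\end{equation}
This is clear for $z\le2$. For $z>2$ it follows from $\tau_U^{z-2}\le\eps^{2-z}$ and $\tau_U^{z-2}\le(kW)^{1-2/z}\le k^{1-2/z}W$.

The next two lemmas compress a layer in two different ways.

\begin{lemma}[Multilevel sketch]\label{lem:multi}
There is a decoder, depending only on the parameters, such that every layer of every dataset has a string of $\tO(kd\,\Gamma)$ bits from which the decoder computes $F(C)\pm\tO(\eps)kW$ for all $C\in\calN$.
\end{lemma}

\begin{lemma}[Coreset in low dimension]\label{lem:lowdim}
Suppose that $s:=300\,\Gamma^{-1/(d+3)}\le1$. Then every layer has a weighted subset with $\tO(k\Gamma^{d/(d+3)})$ points and the same total weight, whose cost is $mF(C)\pm\tO(\eps)kmW$ for all $C\in\calN$.
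\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Store $|P|$, the single points, and the scale and the number $m$ of each layer. This takes $\tO(kd)$ bits. By \eqref{eq:W}, both lemmas give the cost of a layer within $\tO(\eps)\cost_z(P,C)$, and there are $O(\log n)$ layers.

If $s>1$, then $\Gamma<300^3\,\Gamma^{d/(d+3)}$, and we use Lemma~\ref{lem:multi}. If $s\le1$, we use Lemma~\ref{lem:lowdim}. By Lemma~\ref{lem:net}, the weighted subsets and the single points form an $\tO(\eps)$-coreset. Round its weights to multiples of $\eps$. As the coreset is a subset of $P$, this changes each cost by at most $\eps\cost_z(P,C)$, and each weighted point now takes $O(dL)$ bits.

In both cases we get error $\tO(\eps)$ for all center sets with $\tO(kd\,\Gamma^{d/(d+3)})$ bits. Dividing $\eps$ by a suitable polylogarithmic factor changes $\Gamma$ by a polylogarithmic factor, and completes the proof.
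\end{proof}

\subsection{Proof of Lemma~\ref{lem:layers}: Decomposition into Layers}

Let $m(\rho):=\lceil\OPT/(k\rho^z)\rceil$, and let $\rho_0$ be the largest power of two with $m(\rho_0)>n$. We run phases $\rho=2\rho_0,4\rho_0,\dots$. In phase $\rho$, as long as some ball of radius $\rho$ contains at least $m(\rho)$ remaining points, we remove $m(\rho)$ of them as a piece. The pieces of one phase form a layer. We stop just before the first phase with $m(\rho)=1$, which is reached after $O(\log n)$ phases.

At the start of phase $\rho$, every ball of radius $\rho/2$ contains at most $m(\rho/2)-1\le2^zm(\rho)$ remaining points. Hence at most $2^zkm(\rho)$ remaining points lie within $\rho/2$ of an optimal center set. At most $\OPT/(\rho/2)^z\le2^zkm(\rho)$ points lie farther away. So the phase creates at most $2^{z+1}k$ pieces, and at most $2^{z+1}k$ points remain when we stop. In each executed phase $m(\rho)\ge2$, and therefore $km(\rho)\le2\OPT/\rho^z$. Rescaling by $1/(2\rho)$ gives the three properties.\qed

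\subsection{Proof of Lemma~\ref{lem:multi}: The Multilevel Sketch}

We first let the encoder and the decoder share random Gaussian vectors, and remove this assumption at the end. Let $j^*:=\lceil\log_2\eps^{-2}\rceil$.

\head{One sample.} Let $p$ be a uniformly random point of a piece $U$, and put $x:=p-a_U\in\ball$. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors, and let $y_i$ be $\ip{g_i}x$ rounded to the nearest multiple of $\eps$. For a center $c$, with $v:=c-a_U$, and for $1\le j\le j^*$, define
\[
\delta_j(c):=\|v\|+\sqrt{\frac\pi2}\;2^{-j}\sum_{i\le2^j}\Big(|y_i-\ip{g_i}v|-|\ip{g_i}v|\Big).
\]
Condition on $p$. Without the rounding, each summand has mean $\sqrt{2/\pi}\,(\|x-v\|-\|v\|)$ and absolute value at most $|\ip{g_i}x|$, however large $v$ is. The rounding changes $\delta_j(c)$ by $O(\eps)=O(2^{-j/2})$. By (F1), $\delta_j(c)-\|p-c\|$ has sub-Gaussian norm $O(2^{-j/2})$.

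Let $Y_j$ be the $z$-th power of $\min_{c\in C}\delta_j(c)$, after clipping this minimum to $[0,\tau_U]$. Let $Y_0:=f_C(a_U)$. Since $\dist(p,C)\in[0,\tau_U]$, (F1) gives
\begin{equation}\label{eq:Y}
\|Y_j-f_C(p)\|_{\psi_2}=O\big(\tau_U^{z-1}\,2^{-j/2}\sqrt{\log2k}\big)\qquad(0\le j\le j^*).
\end{equation}

\head{The sketch.} We store the anchors. For each piece $U$ and each $1\le j\le j^*$, we draw $N_j:=\lceil d\,\Gamma\,2^{-j}\rceil$ independent samples, each with its own Gaussian vectors. For each of these samples we store $y_1,\dots,y_{2^j}$, from which the decoder can compute $Y_j-Y_{j-1}$ for any $C$.

The decoder estimates the average of $f_C$ on $U$ by $f_C(a_U)$ if $\tau_U>1/\eps$. Otherwise it adds to $f_C(a_U)$, for every $j$, the average of $Y_j-Y_{j-1}$ over the $N_j$ samples of level $j$. It returns the sum over all pieces.

\head{Correctness analysis.} Fix $C$. A piece with $\tau_U>1/\eps$ has error at most $z\tau_U^{z-1}\le z\eps\tau_U^z$. For any other piece the expectation of the estimate telescopes to $\E Y_{j^*}$, so its bias is $\tO(\eps\tau_U^{z-1})$ by \eqref{eq:Y}. These errors sum to $\tO(\eps)kW$. By (F1), \eqref{eq:Y} and \eqref{eq:tau}, the squared sub-Gaussian norm of the centered estimate is at most
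\[
\sum_{U:\,\tau_U\le1/\eps}\ \sum_{j=1}^{j^*}\frac{\tO(\tau_U^{2z-2}\,2^{-j})}{N_j}
\le\frac{\tO(1)}{d\,\Gamma}\cdot\eps^2\,\Gamma\,W\sum_U\tau_U^z=\tO\Big(\frac{\eps^2kW^2}d\Big).
\]
Since $\log|\calN|=\tO(kd)$, with probability $0.9$ the error is $\tO(\eps)kW$ for all $C\in\calN$ simultaneously.

\head{Space complexity analysis.} The number of stored values $y_i$ is
\[
O(k)\sum_{j\le j^*}N_j2^j\le O(k)\sum_{j\le j^*}(d\,\Gamma+2^j)=\tO(kd\,\Gamma),
\]
because $2^{j^*}\le2\Gamma$. With probability $0.9$ all of them are $O(L)$ in absolute value, and then each takes $O(L)$ bits. The anchors take $O(kdL)$ bits.

\head{Removing the shared randomness.} We argue as in Newman's theorem \cite{New91}. The Gaussian vectors form an array whose shape depends only on the parameters. For each layer, with probability at least $0.8$ over the array, some choice of samples satisfies both guarantees above. Fix one decomposition of each dataset; there are then $\exp(O(ndL))$ layers in all. By a union bound, there is a list of $O(ndL)$ arrays that contains a good array for every layer. This list is part of the decoder, and the sketch names an array with $O(L)$ more bits.\qed

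\subsection{A Partition for All Convex Functions}

This subsection prepares the proof of Lemma~\ref{lem:lowdim}. We fix $0<s\le1$ and assume that $d$ and $\log(1/s)$ are $O(L)$, as they are in that lemma. Let $\calH$ be the set of convex $1$-Lipschitz functions on $\ball$. For a finitely supported nonnegative measure $\nu$ on $\ball$ with mass $|\nu|$ and barycenter $\bar\nu$, define the \emph{Jensen gap}
\[
J(\nu,h):=\int h\,d\nu-|\nu|\,h(\bar\nu),
\]
with $J(0,h):=0$. It is linear in $h$, vanishes when $h$ is affine, and is at most $2|\nu|\,\|h\|_\infty$ in absolute value. For convex $h$ it is nonnegative and superadditive in $\nu$, so it can only decrease when points are removed. For $h\in\calH$ it is at most $2|\nu|$.

The first lemma is essentially due to Dudley and Bronshtein \cite{Dud74,Bro76}. We include the proof to keep track of the dependence on $d$.

\begin{lemma}[One convex function]\label{lem:dudley}
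For every $h\in\calH$, the ball $\ball$ splits into at most $(9/s)^d$ regions of diameter at most $s$, each with an affine $1$-Lipschitz function $\ell$ such that $\ell\le h$ on $\ball$ and $h\le\ell+s^2/2$ on the region. Consequently, up to additive constants, $\calH$ has an $s^2$-net in the supremum norm, contained in $\calH$, whose cardinality has logarithm $\tO((9/s)^d)$.
\end{lemma}

\begin{proof}
Choose a subgradient $\gamma(p)\in\ball$ of $h$ at each $p\in\ball$. Cover $2\ball$ by at most $(9/s)^d$ balls of radius $s/2$, and group the points $p$ by the first ball that contains $p+\gamma(p)$. For $p,q$ in one group,
\[
\|p-q\|^2+2\ip{\gamma(p)-\gamma(q)}{p-q}\le s^2.
\]
By convexity, $0\le h(p)-h(q)-\ip{\gamma(q)}{p-q}\le\ip{\gamma(p)-\gamma(q)}{p-q}$. Hence $\|p-q\|\le s$, and the tangent at any one point $q$ of the group can serve as $\ell$.

For the net, normalize $h(0)=0$ and take the maximum of these tangents. Round each slope to an $s^2/4$-net of $\ball$, and each intercept, which lies in $[-2,0]$, to a multiple of $s^2/4$.
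\end{proof}

The next lemma turns a bound in expectation for each function into a bound for all functions. The point is that a large gap is already detected by a coarse net.

\begin{lemma}[From one function to all]\label{lem:uniform}
Let $d\ge2$ and $B\ge(9/s)^d$. Let $\nu_1,\dots,\nu_r$ be independent random measures on $\ball$, each of mass at most $b$. Suppose that the expected number of nonzero $\nu_i$ is at most $B$, and that $\E\sum_iJ(\nu_i,h)\le Bbs^2$ for every $h\in\calH$. Then, with probability at least $1-1/(10n)$, only $\tO(B)$ of the measures are nonzero and $\sum_iJ(\nu_i,h)\le\tO(Bbs^2)$ for all $h\in\calH$.
\end{lemma}

\begin{proof}
The first claim is (F2). For each $\lambda\in\{s^2,2s^2,4s^2,\dots\}$ with $\lambda\le1$, let $\calH_\lambda$ be the $\lambda$-net given by Lemma~\ref{lem:dudley} with $\sqrt\lambda$ in place of $s$. Since $d\ge2$,
\[
(9/\sqrt\lambda)^d=(9/s)^d(s^2/\lambda)^{d/2}\le Bs^2/\lambda,\qquad\text{so}\qquad\log|\calH_\lambda|=\tO(Bs^2/\lambda).
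\]
For $h'\in\calH_\lambda$, the number of $i$ with $J(\nu_i,h')\ge\lambda b$ is a sum of independent indicators with mean at most $Bs^2/\lambda$. By (F2) and a union bound, with the required probability all these numbers are $\tO(Bs^2/\lambda)$.

Now let $h\in\calH$. If $J(\nu_i,h)\ge3\lambda b$, then $J(\nu_i,h')\ge\lambda b$ for the net point $h'\in\calH_\lambda$ that approximates $h$. So for each $\lambda$, the gaps in $[3\lambda b,6\lambda b)$ sum to $\tO(Bbs^2)$. These ranges cover $[3s^2b,2b]$, and the gaps below $3s^2b$ also sum to $\tO(Bbs^2)$.
\end{proof}

A \emph{random summary} of a multiset $Q$ is a random nonnegative measure $\nu_Q$ on at most $d+1$ points of $Q$ that always has the mass and barycenter of $Q$, and satisfies $\E\nu_Q=Q$. It always exists. Indeed, the nonnegative weightings of $Q$ with the right mass and barycenter form a polytope defined by $d+1$ equations. Its vertices have at most $d+1$ nonzero entries, and the unit weighting is a convex combination of them. Note that $\E J(\nu_Q,h)=J(Q,h)$.

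\begin{lemma}[Partition with small Jensen gap]\label{lem:partition}
Let $V$ be a multiset of $N\le n$ points in $\ball$, and let $b_0\ge1$ be an integer. Then $V$ has a partition into $\tO((9/s)^d+N/b_0)$ \emph{cells}, each of diameter at most $s$ and size at most $b_0$, such that
\[
\sum_QJ(Q,h)\le\tO(Ns^2)\qquad\text{for all }h\in\calH.
\]
For independent random summaries of the cells, with probability at least $1-1/(10n)$ the same bound holds for $\sum_QJ(\nu_Q,h)$ and all $h\in\calH$.
\end{lemma}

\begin{proof}
Let $M:=(9/s)^d$. If $N\le M$, use singletons. Otherwise put $b:=\min\{b_0,\lceil N/M\rceil\}$ and $B:=M+N/b$. Then $b\le2N/M$, $B\le2M+N/b_0$ and $N\le Bb\le3N$. Call a partition \emph{admissible} if it has at most $B$ cells, each of diameter at most $s$ and size at most $b$.

If $d=1$, take an admissible partition into runs of consecutive points. A measure of mass at most $b$ on a cell has gap at most $bs$ times the increase of the slope of $h$ across the interior of the cell's convex hull. These increases sum to at most $2$. So both sums of gaps are always at most $2bs\le Ns^2$.

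Let $d\ge2$. For a single $h\in\calH$, cut the points in each region of Lemma~\ref{lem:dudley} into as few cells of size at most $b$ as possible. This partition is admissible, and its total gap is at most $Ns^2$. The total gap is linear in $h$, the set $\calH$ is convex, and there are finitely many admissible partitions. By the minimax theorem, there is a distribution on admissible partitions whose expected total gap is at most $Ns^2$ for every $h\in\calH$. Let $x_Q$ be the probability that $Q$ is a cell. Then
\[
\sum_{Q\ni p}x_Q=1\ \ (p\in V),\qquad\sum_Qx_Q\le B,\qquad\sum_Qx_QJ(Q,h)\le Bbs^2\ \ (h\in\calH).
\]
Select each $Q$ independently with probability $\min\{1,x_Q\ln(10n)\}$. With probability at least $0.9$, the selected cells cover $V$. Apply Lemma~\ref{lem:uniform} with $B\ln(10n)$ in place of $B$. It follows that some cover has $\tO(B)$ cells and total gap $\tO(Ns^2)$ for all $h$. Keep each point in just one of its cells; this does not increase the gaps. The last claim follows by applying Lemma~\ref{lem:uniform} to the summaries, with $\tO(B)$ in place of $B$.
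\end{proof}

\subsection{Proof of Lemma~\ref{lem:lowdim}: A Coreset in Low Dimension}

Let $M_0:=\Gamma^{d/(d+3)}$, so that
\begin{equation}\label{eq:s}
33^d(9/s)^d\le M_0\qquad\text{and}\qquad s^3\,\Gamma/M_0=300^3.
\end{equation}
Since $s\le1$, we have $d=O(\log\Gamma)=O(L)$. If $m\le M_0$, keep the whole layer. Otherwise let $b_0:=\lceil m/M_0\rceil\le2m/M_0$.

By (F3), split each piece $U$ into at most $33^d$ \emph{patches} of diameter at most $1/8$. Partition each patch by Lemma~\ref{lem:partition}, applied in the ball $a_U+\ball$. Replace every cell $Q$ by an independent random summary $\nu_Q$. By \eqref{eq:s} there are $\tO(M_0)$ cells per piece, so the result has $\tO(kM_0)$ points. With probability at least $0.9$, the last claim of Lemma~\ref{lem:partition} holds in all patches; call this event $\mathcal E$.

\head{The cost as a difference of convex functions.} Fix $C$ and a patch $V\subseteq U$. Let $K$ be the convex hull of $V$, and let $C_V$ be the set of centers within distance $1/8$ of $K$. Put
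\[
\kappa_V:=\frac{|V|}m\,(1+|C_V|)\,\tau_U^z.
\]
Each center in $C_V$ is within $1/4$ of every point of $V$. So $\sum_V|V||C_V|\le2^zkm$ by Lemma~\ref{lem:layers}, and $\tau_U\le3$ whenever $C_V\ne\emptyset$. Therefore
\begin{equation}\label{eq:kappa}
\sum_V\kappa_V=O(kW).
\end{equation}

Let $C'$ be the set of centers that are nearest to some point of $K$. For $c\in C'\setminus C_V$ and $p\in K$ we have $1/8\le\|p-c\|\le2\tau_U$. Hence the Hessian of $\|p-c\|^z$ has norm at most $z^2\|p-c\|^{z-2}\le2A\tau_U^{z-1}$, where $A:=2^{z+1}z^2$. On $K$, define
\[
h_1(p):=A\tau_U^{z-1}\|p-a_U\|^2+\sum_{c\in C_V}\|p-c\|^z,\qquad h_2(p):=\max_{c\in C'}\big(h_1(p)-\|p-c\|^z\big).
\]
Each function in the maximum is convex, by the Hessian bound if $c\notin C_V$, and by cancellation if $c\in C_V$. Thus $f_C=h_1-h_2$ on $K$, where $h_1$ and $h_2$ are convex and $O((1+|C_V|)\tau_U^{z-1})$-Lipschitz. Their sum extends to a convex function $h_V$ on $\R^d$ with a Lipschitz constant of the same order. For every measure $\nu$ on $K$ we have $|J(\nu,f_C)|\le J(\nu,h_V)$, and Lemma~\ref{lem:partition} gives
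\begin{equation}\label{eq:gap}
\frac1m\sum_{Q\subseteq V}J(Q,h_V)\le\tO(s^2\kappa_V/\tau_U).
\end{equation}
On $\mathcal E$, the same holds with $\nu_Q$ in place of $Q$.

\head{The error.} Since $\nu_Q$ has the mass and barycenter of $Q$, the error in $F(C)$ is $\sum_QX_Q$, where
\[
X_Q:=\frac1m\big(J(\nu_Q,f_C)-J(Q,f_C)\big).
\]
On $\mathcal E$, the pieces with $\tau_U>s^2/\eps$ contribute at most $\tO(\eps)kW$ in total, by \eqref{eq:gap} and \eqref{eq:kappa}.

The other pieces have $\tau_U\le s^2/\eps\le1/\eps$, so \eqref{eq:tau} applies to them. Their variables $X_Q$ are independent and centered. By the Lipschitz bound, $|J(\nu_Q,f_C)|$ and $|J(Q,f_C)|$ are at most $b_0sz\tau_U^{z-1}$. With \eqref{eq:tau} and \eqref{eq:s}, this gives
\[
|X_Q|=O\Big(\frac s{M_0}\,\tau_U^{z-1}\Big)=O\Big(\frac s{M_0}\cdot\frac{s^2}\eps\cdot\eps^2\,\Gamma\,W\Big)=O(\eps W).
\]
Also $\E J(\nu_Q,f_C)^2\le b_0sz\tau_U^{z-1}J(Q,h_V)$. By \eqref{eq:gap}, the total variance over these pieces is at most
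\[
\tO\Big(\frac{s^3}{M_0}\sum_V\tau_U^{z-2}\kappa_V\Big)=\tO\Big(\frac{s^3}{M_0}\cdot\eps^2\,\Gamma\,W\cdot kW\Big)=\tO(\eps^2kW^2).
\]
Here $\log|\calN|=\tO(k)$. By (F2) and a union bound, with probability $0.9$ these pieces contribute $\tO(\eps)kW$ for all $C\in\calN$. This event and $\mathcal E$ hold together with positive probability.\qed

\section{Proof of Theorem~\ref{thm:lower}: Space Lower Bounds}\label{sec:lower}

As in \cite{ZTHH24}, we construct many datasets, no two of which can share a sketch. We keep the assumptions and the number $\Lambda$ of Theorem~\ref{thm:lower}, and write $\spc$ for $\spc(n,\Delta,k,z,d,\eps)$.

\subsection{Proof of Theorem~\ref{thm:lower}}

For a finitely supported signed measure $\nu$ on $\ball$ with total mass zero, define
\[
G_\nu(u,b):=\int|\ip pu-b|\,d\nu(p),\qquad\|\nu\|_*:=\max_{\|u\|=1,\ |b|\le1}|G_\nu(u,b)|.
\]
The first lemma shows that $B$ points can carry about $d'$ bits each in dimension $d'$, in a way that this norm can see.

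\begin{lemma}[A large family of blocks]\label{lem:block}
For all integers $d',B\ge1$ there are an integer $D=\Omega(Bd'/\log2B)$, a number $R$ with $\sqrt{d'}\le R\le4\sqrt{d'}B^{1/d'}$, and $B$-point sets $X_\sigma\subseteq\ball\cap R^{-1}\Z^{d'}$ for $\sigma\in\{0,1\}^D$, with the following property. If $\sigma$ and $\sigma'$ differ in $\delta D$ positions, then
\[
\|X_\sigma-X_{\sigma'}\|_*=\Omega\big(\delta\,B^{1/2-3/(2d')}/\log^32B\big).
\]
\end{lemma}

The second lemma assembles blocks into datasets. Its parameter $T$ equals $1$ for the first part of the theorem.

\begin{lemma}[From blocks to cost differences]\label{lem:family}
There is a constant $c=c(z)\in(0,1]$ such that the following holds. Let $T,B\ge1$ be integers with $3T-1\le k$ and $kTB\le n$. If $T=1$, put $d_1:=0$ and $\theta:=0$. If $T>1$, assume $d\ge4$, and put $d_1:=\lfloor d/2\rfloor$ and $\theta:=4T^{2/(d_1-1)}$. Let $d_2:=d-d_1$. If
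\begin{equation}\label{eq:cond}
(1+\theta^2)\,T^{1/z}\,B^{1/2+3/(2d_2)}\le A:=\frac c{\eps\Lambda^5},
\end{equation}
then $\spc=\Omega(kTBd/\Lambda)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Distinct $k$-point subsets of $[\Delta]^d$ need distinct sketches, since each has cost zero only when it is itself the center set \cite{ZTHH24}. As $\Delta\ge2k^{1/d}$, this gives $\spc\ge k\log_2(\Delta^d/k)\ge kd$.

\emph{First part.} If $A<1$, then $\eps^{-2}=O(\Lambda^{10})$, and the bound $kd$ suffices. Otherwise apply Lemma~\ref{lem:family} with $T=1$ and $B=\lfloor\min\{n/k,A^{2d/(d+3)}\}\rfloor$.

\emph{Second part.} Let $a:=20z+6$ and $A':=A\eps^{a/d}/17$. If $A'<1$, then $\Gamma\eps^{za/d}\le(\eps^{a/d-1})^z=O(\Lambda^{5z})$, and again the bound $kd$ suffices. So let $A'\ge1$, which forces $d>a$. Choose
\[
T:=\Big\lfloor\min\Big\{\frac{k+1}3,\ A'^{\,z},\ \frac nk\Big\}\Big\rfloor,\qquad
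B:=\Big\lfloor\min\Big\{A'^{\,2}T^{-2/z},\ \frac n{kT}\Big\}\Big\rfloor.
\]
Then $1\le T\le\eps^{-z}$ and $1\le B\le\eps^{-2}$. We have $d_2\ge d/2$, and $d_1-1\ge d/5$ if $T>1$. Hence $1+\theta^2\le17\eps^{-20z/d}$ and $B^{3/(2d_2)}\le\eps^{-6/d}$. Together with $T^{1/z}B^{1/2}\le A'$, this gives \eqref{eq:cond}. Considering which term attains each minimum, and using $\eps A'\le1$, we find
\[
TB=\Omega\big(\min\{n/k,\ A'^{\,2}k^{1-2/z},\ A'^{\,z}\}\big)=\Omega\big(\min\{n/k,\ (\eps A')^z\,\Gamma\}\big).
\]
Since $(\eps A')^z=\Omega(\eps^{za/d}\Lambda^{-5z})$, Lemma~\ref{lem:family} gives the claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:block}: A Large Family of Blocks}

Write $\hat\nu(\xi):=\int e^{i\ip\xi p}d\nu(p)$. We first show that $\|\nu\|_*$ controls this Fourier transform.

\begin{lemma}[Fourier bounds]\label{lem:fourier}
For every unit vector $u$, every $r\ge0$ and every $r_0\ge1$,
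\[
|\hat\nu(ru)|\le(r^2+r)\|\nu\|_*\qquad\text{and}\qquad\int_0^{r_0}|\hat\nu(ru)|^2\,dr\le7r_0^4\,\|\nu\|_*^2.
\]
\end{lemma}

\begin{proof}
For a twice continuously differentiable function $\psi$ and $|x|\le1$,
\[
\psi(x)=\frac12\int_{-1}^1\psi''(b)\,|x-b|\,db+\frac{\psi'(1)+\psi'(-1)}2\,x+\text{const},
\]
as one checks by differentiating. Take $\psi(x)=e^{irx}$ and $x=\ip pu$, and integrate against $\nu$. Since $\nu$ has total mass zero, $\int\ip pu\,d\nu=G_\nu(u,-1)$. Thus
\[
\hat\nu(ru)=-\frac{r^2}2\int_{-1}^1e^{irb}\,G_\nu(u,b)\,db+ir\cos(r)\,G_\nu(u,-1).
\]
The first bound is immediate. By Plancherel's theorem, the integral over $b$ has squared $L^2(dr)$-norm at most $4\pi\|\nu\|_*^2$. So the left side of the second bound is at most $(2\pi r_0^4+\frac23r_0^3)\|\nu\|_*^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Let $\ell:=\lceil\log_22B\rceil$, and write $\nu:=X_\sigma-X_{\sigma'}$. In both cases below we prove the bound with $\sqrt\delta\ge\delta$ in place of $\delta$.

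\head{High dimension: $d'\ge2\ell$.} Fix distinct addresses $x_1,\dots,x_B\in\{0,1\}^\ell$. Let $D:=B(d'-\ell)$, and cut $\sigma$ into payloads $y_1,\dots,y_B\in\{0,1\}^{d'-\ell}$. With $q:=\lceil\sqrt{d'/\ell}\,\rceil$ and $R:=3\sqrt{d'}$, put
\[
X_\sigma:=\{(qx_j,y_j)/R:j\in[B]\}.
\]
These points lie in $\ball$, because $q^2\ell\le4d'$. Let $y_j'$ be the payloads of $\sigma'$. For uniformly random $\omega\in\{0,1\}^\ell$, Parseval's identity gives
\[
\E\Big\|\sum_j(-1)^{\ip\omega{x_j}}(y_j-y_j')\Big\|^2=\sum_j\|y_j-y_j'\|^2=\delta D.
\]
So there are $\omega$ and a unit vector $v$ such that the numbers $\beta_j:=\ip v{y_j}/R$ and $\beta_j':=\ip v{y_j'}/R$ satisfy
\[
\Big|\sum_j(-1)^{\ip\omega{x_j}}(\beta_j-\beta_j')\Big|\ge\frac{\sqrt{\delta D}}R\ge\sqrt{\frac{\delta B}{18}}.
\]
Let $\xi:=\pi R\omega/q$, so that $\|\xi\|\le3\pi\ell$. For every real $\eta$,
\[
\hat\nu(\xi,\eta v)=\sum_j(-1)^{\ip\omega{x_j}}\big(e^{i\eta\beta_j}-e^{i\eta\beta_j'}\big).
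\]
Extend the identity function on $[-1,1]$ to a fixed smooth function with compact support. By Fourier inversion, there is a Schwartz function $\phi$ with $\beta=\int\phi(\eta)e^{i\eta\beta}d\eta$ for all $|\beta|\le1$. Lemma~\ref{lem:fourier} now gives
\[
\sqrt{\frac{\delta B}{18}}\le\int|\phi(\eta)|\,|\hat\nu(\xi,\eta v)|\,d\eta\le O(\|\nu\|_*)\int|\phi(\eta)|(\ell^2+\eta^2)\,d\eta=O(\ell^2)\,\|\nu\|_*.
\]

\head{Low dimension: $d'<2\ell$.} Let $D:=B$, $q:=\lceil(2B)^{1/d'}\rceil$ and $R:=q\sqrt{d'}$. Choose $B$ disjoint pairs of points in $\{0,\dots,q-1\}^{d'}/R\subseteq\ball$. The set $X_\sigma$ contains the first or second point of the $j$-th pair, according to $\sigma_j$.

The measure $\nu$ has $2\delta B$ atoms, each of weight $\pm1$. For $\xi$ uniform in $[-\pi R,\pi R]^{d'}$, orthogonality gives $\E|\hat\nu(\xi)|^2=2\delta B$. Condition on the direction $u$ of $\xi$. Then $\|\xi\|$ has density $d'r^{d'-1}/r_u^{d'}\le d'/r_u$ on an interval $[0,r_u]$, where $\pi R\le r_u\le\pi R\sqrt{d'}$. By Lemma~\ref{lem:fourier},
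\[
2\delta B\le\frac{d'}{\pi R}\cdot7\big(\pi R\sqrt{d'}\big)^4\|\nu\|_*^2=O\big(d'^{\,9/2}B^{3/d'}\big)\|\nu\|_*^2.
\]
Since $d'<2\ell$, both this bound and the value of $D$ are as claimed.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:family}: From Blocks to Cost Differences}

The following lemma lets us treat all powers $z$ at once.

\begin{lemma}[Extracting the linear term]\label{lem:extract}
Let $H(y):=\sum_{j=1}^N\pm(1-2\alpha_jy+\gamma_jy^2)^{z/2}$, where $|\alpha_j|\le2$ and $|\gamma_j|\le4$, and let $t\ge16$. If $|H(y)|=O(\eps N)$ on $[1/(4\Lambda^2t),1/t]$, then $|H'(0)|=O(\Lambda^2t\,\eps N)$.
\end{lemma}

\begin{proof}
On the complex disk $|y|\le1/8$ we have $|2\alpha_jy|+|\gamma_jy^2|<1$. So $H$ is analytic there and bounded by $2^{z/2}N$. By Cauchy's estimates, its Taylor polynomial $\pi$ of degree $\Lambda$ differs from it by at most $2^{z/2}N2^{-\Lambda}=O(\eps N)$ on $[0,1/t]$. Let $S:=\max_{[0,1/t]}|\pi|$. By (F5), $|\pi'|\le2\Lambda^2tS$ on this interval, so $\pi$ varies by at most $S/2$ on $[0,1/(4\Lambda^2t)]$. Hence $S\le O(\eps N)+S/2$, and $|H'(0)|=|\pi'(0)|\le2\Lambda^2tS=O(\Lambda^2t\,\eps N)$.
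\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:family}]
Take $D$, $R$ and the blocks $X_\sigma$ from Lemma~\ref{lem:block} with $d'=d_2$. By \eqref{eq:cond}, $\log2B=O(\Lambda)$. We work in the lattice $R^{-1}\Z^d\subseteq\R^{d_1}\times\R^{d_2}$ and rescale by $R$ at the end. Let $t:=16T^{1/z}$.

\head{Stars.} Suppose first that $T>1$. By (F3), the unit ball of $\R^{d_1-1}$ contains $T$ points at pairwise distance at least $T^{-1/(d_1-1)}$. Lift them to unit vectors $v_1,\dots,v_T$ in the upper hemisphere of $\R^{d_1}$. Then $\theta(1-\ip{v_i}{v_{i'}})\ge2$ for $i\ne i'$. Let $w_i$ be a lattice point nearest to $\theta v_i$. It is within $1/2$ of $\theta v_i$, since $R\ge\sqrt{d_1}$. Therefore
\begin{equation}\label{eq:sep}
\ip{w_{i'}-w_i}{v_{i'}}\ge1\qquad(i\ne i').
\end{equation}
If $T=1$, the first factor is trivial and $v_1=w_1=0$. A \emph{star} is a set $\bigcup_{i\le T}\{w_i\}\times X_{\sigma_i}$ made of $T$ blocks.

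\head{Datasets.} Let $K:=\lfloor k/(3T-1)\rfloor$, so that $k/6\le KT\le k/2$. A dataset consists of $T$ \emph{groups}, each containing $K$ translated stars. A group has $KT$ blocks and $N:=KTB$ points, so a dataset has $TN\le n$ points. The labels $\sigma$ of the blocks in one group form a word of length $KTD$. We require this word to lie in the code from (F4), and choose it freely for each group. The logarithm of the number of choices is
\[
\Omega(T\cdot KTD)=\Omega(kTBd/\Lambda).
\]

Let $r_*:=12(1+\theta)\Lambda^2t$. Place the origins of the $KT$ stars at fixed lattice points of a cubic array, with $\lceil k^{1/d}\rceil$ points per side and spacing between $5r_*$ and $6r_*$. After rescaling by $R$, all datasets fit in a cube of side
\[
O(k^{1/d}Rr_*)=O\big(k^{1/d}\sqrt d\,B^{1/d_2}(1+\theta)T^{1/z}\Lambda^2\big)=O\big(c\,k^{1/d}\sqrt d/\eps\big),
\]
by \eqref{eq:cond}. For small $c$ they fit in $[\Delta]^d$. It remains to show that different choices of codewords cannot have the same sketch.

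\head{Center sets.} Suppose that $P$ and $P'$ have the same sketch but different codewords in some group, which we call \emph{active}. Put one center at the origin of each inactive star. For each active block choose a unit vector $u\in\R^{d_2}$ and a number $b\in[-1,1]$. Given $\lambda\in[t,4\Lambda^2t]$, the $i$-th block of an active star receives the two centers
\[
(w_i,bu)+\lambda(\theta v_i,\pm u),
\]
relative to the origin of its star. This uses $(T-1)K+2TK\le k$ centers. All points and centers of a star lie within $r_*$ of its origin, so each point is served by a center of its own star.

The squared distance from a point $(w_i,x)$ to the nearer center of its own block is
\begin{equation}\label{eq:own}
\lambda^2(1+\theta^2)-2\lambda\,|\ip xu-b|+\|x-bu\|^2\le\lambda^2(1+\theta^2)+4.
\end{equation}
If $T>1$, then by \eqref{eq:sep} and $\theta\ge4$, its squared distance to a center of another block $i'$ is at least
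\[
\big(\lambda^2\theta^2+2\lambda\theta\ip{w_{i'}-w_i}{v_{i'}}\big)+(\lambda^2-4\lambda)\ge\lambda^2(1+\theta^2)+4\lambda.
\]
So each active point is served by its own block. Let $Z:=\lambda^z(1+\theta^2)^{z/2}$. The active points cost $O(ZN)$ in total. The inactive points cost at most $TN(\theta+2)^z=O(ZN)$, since $T\le\lambda^z$. As $P$ and $P'$ have the same sketch, every such center set $C$ satisfies
\begin{equation}\label{eq:same}
|\cost_z(P,C)-\cost_z(P',C)|=O(\eps ZN).
\end{equation}

\head{Comparing two center sets.} For each active block $j\in[KT]$, let $\nu_j$ be the difference of the sets $X_\sigma$ used there by $P$ and by $P'$. Let $C_\lambda^+$ use, in every active block, a pair $(u,b)$ that maximizes $G_{\nu_j}$. Let $C_\lambda^-$ use minimizers instead. With $y:=1/\lambda$, define
\[
H(y):=\frac1Z\Big(\cost_z(P,C_\lambda^+)-\cost_z(P',C_\lambda^+)-\cost_z(P,C_\lambda^-)+\cost_z(P',C_\lambda^-)\Big).
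\]
The inactive stars cancel. By \eqref{eq:own}, $H$ is a sum of $4N$ terms of the form in Lemma~\ref{lem:extract}, with $\alpha=|\ip xu-b|/(1+\theta^2)$ and $\gamma=\|x-bu\|^2/(1+\theta^2)$. So \eqref{eq:same} and that lemma give
\[
\frac z{1+\theta^2}\sum_j\big(\max G_{\nu_j}-\min G_{\nu_j}\big)=|H'(0)|=O(\Lambda^2t\,\eps N).
\]
Since $G_\nu(u,1)=-G_\nu(u,-1)$, we have $\max G_\nu\ge0\ge\min G_\nu$. Hence $\max G_\nu-\min G_\nu\ge\|\nu\|_*$, and
\[
\sum_j\|\nu_j\|_*=O\big((1+\theta^2)\,T^{1/z}\Lambda^2\,\eps N\big).
\]
On the other hand, the two codewords differ in at least a quarter of their positions. Lemma~\ref{lem:block} gives
\[
\sum_j\|\nu_j\|_*=\Omega\big(KT\,B^{1/2-3/(2d_2)}/\Lambda^3\big)=\Omega\big(N\,B^{-1/2-3/(2d_2)}/\Lambda^3\big).
\]
The hidden constants do not depend on $c$. For small enough $c$, the last two bounds contradict \eqref{eq:cond}.
\end{proof}

\section{Application to Coresets in Fixed Dimension}

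\begin{corollary}[Coreset size in fixed dimension]\label{cor:coreset}
Fix $d\ge1$ and $1\le z\le2$, and let $k\ge2$ and $\eps\le1/4$. Every dataset of at most $n$ points in $[\Delta]^d$ has an $\eps$-coreset of size $\tO(k\eps^{-2d/(d+3)})$. There is a dataset with $n,\Delta\le\operatorname{poly}(k/\eps)$ for which every $\eps$-coreset has size $\tilde\Omega(k\eps^{-2d/(d+3)})$. The hidden constants may depend on $d$.
\end{corollary}

\begin{proof}
For the upper bound, decrease $\eps$ by a constant factor so that $300\,\Gamma^{-1/(d+3)}\le1$. The proof of Theorem~\ref{thm:upper} then constructs the coreset.

For the lower bound, take $n=\lceil k/\eps^2\rceil$ and $\Delta=\lceil k^{1/d}\sqrt d/\eps\rceil$, and suppose that every dataset has an $\eps$-coreset of size $S$. Its total weight is at most $2n$, as a distant center shows. Rounding the weights to multiples of $\eps$ gives sketches with error $2\eps$ and $O(SdL)$ bits. Now apply the first part of Theorem~\ref{thm:lower}.
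\end{proof}

Huang, Huang, Huang and Wu \cite{HHHW23} proved a lower bound of $\Omega(k/\eps)$ for \kMedian\ coresets on the line, with no restriction on $n$ and $\Delta$. For $d=1$, Corollary~\ref{cor:coreset} gives $\tO(k/\sqrt\eps)$. So their bound requires very large $n\Delta$, and some dependence on $n\Delta$ in the corollary is unavoidable.

\section{Conclusions and Future Work}

We determined the space complexity of Euclidean \kMedian\ and \kMeans\ up to logarithmic factors, for all $k\ge2$ and all dimensions. For larger powers $z$ we did so when $d=\Omega(\log(1/\eps))$ or $k$ is constant. For \kMedian\ and \kMeans, coresets are an optimal compression scheme in fixed dimension, but storing one point by point is wasteful when both $k$ and $d$ are large.

Three questions remain. The first is the exact exponent for $z>2$ when $d$ is fixed and $k$ is large. The second is the correct power of the logarithmic factors. The third is algorithmic: our decoder contains a list of Gaussian arrays whose existence is proved by a counting argument, and it would be useful to reach the same space with efficient encoding and decoding, in particular over a data stream.

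\begin{thebibliography}{99}
\small

\bibitem{Bar93} A.~R. Barron. Universal approximation bounds for superpositions of a sigmoidal function. \emph{IEEE Trans. Inform. Theory}, 39, 1993.

\bibitem{Bre93} L.~Breiman. Hinging hyperplanes for regression, classification, and function approximation. \emph{IEEE Trans. Inform. Theory}, 39, 1993.

\bibitem{Bro76} E.~M. Bronshtein. $\eps$-entropy of convex sets and functions. \emph{Siberian Math. J.}, 17, 1976.

\bibitem{CW89} B.~Chazelle and E.~Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. \emph{Discrete Comput. Geom.}, 4, 1989.

\bibitem{CLSS22} V.~Cohen-Addad, K.~G. Larsen, D.~Saulpic, and C.~Schwiegelshohn. Towards optimal lower bounds for $k$-median and $k$-means coresets. In \emph{STOC}, 2022.

\bibitem{CSS21} V.~Cohen-Addad, D.~Saulpic, and C.~Schwiegelshohn. A new coreset framework for clustering. In \emph{STOC}, 2021.

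\bibitem{CWWZ26} V.~Cohen-Addad, L.~Wang, D.~P. Woodruff, and S.~Zhou. Distributed algorithms for Euclidean clustering. arXiv:2603.08615, 2026.

\bibitem{Dud74} R.~M. Dudley. Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory}, 10, 1974.

\bibitem{FSS20} D.~Feldman, M.~Schmidt, and C.~Sohler. Turning big data into tiny data: Constant-size coresets for $k$-means, PCA, and projective clustering. \emph{SIAM J. Comput.}, 49, 2020.

\bibitem{Gil08} M.~B. Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.}, 56, 2008.

\bibitem{Har09} S.~Har-Peled. Approximating spanning trees with low crossing number. arXiv:0907.1131, 2009.

\bibitem{HM04} S.~Har-Peled and S.~Mazumdar. On coresets for $k$-means and $k$-median clustering. In \emph{STOC}, 2004.

\bibitem{Hei01} S.~Heinrich. Multilevel Monte Carlo methods. In \emph{Large-Scale Scientific Computing}, 2001.

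\bibitem{HHLX26} J.~Hu, L.~Huang, J.~Li, and B.~Xu. Tight coreset bounds for $(k,z)$-clustering in Euclidean and doubling metrics. arXiv:2610.34373, 2026.

\bibitem{HHHW23} L.~Huang, R.~Huang, Z.~Huang, and X.~Wu. On coresets for clustering in small dimensional Euclidean spaces. arXiv:2302.13737, 2023.

\bibitem{HLW24} L.~Huang, J.~Li, and X.~Wu. On optimal coreset construction for Euclidean $(k,z)$-clustering. In \emph{STOC}, 2024.

\bibitem{LLW23} Y.~Li, H.~Lin, and D.~P. Woodruff. The $\ell_p$-subspace sketch problem in small dimensions with applications to support vector machines. arXiv:2211.07132, 2022.

\bibitem{LWW21} Y.~Li, R.~Wang, and D.~P. Woodruff. Tight bounds for the subspace sketch problem with applications. arXiv:1904.05543, 2019.

\bibitem{Mat96} J.~Matou\v{s}ek. Improved upper bounds for approximation by zonotopes. \emph{Acta Math.}, 177, 1996.

\bibitem{MP03} R.~R. Mettu and C.~G. Plaxton. The online median problem. \emph{SIAM J. Comput.}, 32, 2003.

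\bibitem{New91} I.~Newman. Private vs. common random bits in communication complexity. \emph{Inform. Process. Lett.}, 39, 1991.

\bibitem{SX24} J.~W. Siegel and J.~Xu. Sharp bounds on the approximation rates, metric entropy, and $n$-widths of shallow neural networks. \emph{Found. Comput. Math.}, 24, 2024.

\bibitem{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{WWXZ26} L.~Wang, D.~P. Woodruff, S.~Xie, and S.~Zhou. Space-optimal streaming algorithms via efficient encodings. arXiv:2611.40650, 2026.

\bibitem{ZTHH24} X.~Zhu, Y.~Tian, L.~Huang, and Z.~Huang. Space complexity of Euclidean clustering. arXiv:2403.02971, 2024.

\end{thebibliography}

\end{document}
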